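\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\begin{document}
\title{Global existence implies scattering for the radial, defocusing, intercritical nonlinear Schr{\"o}dinger equation when $d \geq 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent \textbf{Abstract:} We study the defocusing nonlinear Schr{\"o}dinger equation in dimensions $d \geq 4$, for every power between the mass-critical and the energy-critical one. We prove that a radial solution with data in the critical Sobolev space either blows up in finite time or scatters. No bound on the critical norm is assumed, and the mass and energy may both be infinite. In particular, all radial data of finite energy in the critical space scatter. The same holds for $4/3 < p < 12/7$ when $d = 3$. The main tool is a Morawetz estimate that is controlled by the mass alone.

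\section{Introduction}
The defocusing nonlinear Schr{\"o}dinger initial value problem on $\mathbf{R}^{d}$ is
\begin{equation}\label{nls}
i u_{t} + \Delta u = F(u) = |u|^{p} u, \qquad u(0) = u_{0}.
\end{equation}
When they are finite, the mass and the energy
$$M(u) = \int |u|^{2} dx, \qquad E(u) = \frac{1}{2} \int |\nabla u|^{2} dx + \frac{1}{p + 2} \int |u|^{p + 2} dx$$
do not depend on time. The scaling
\begin{equation}\label{scaling}
u(t,x) \mapsto \lambda^{2/p} u(\lambda^{2} t, \lambda x)
\end{equation}
maps solutions to solutions and preserves the $\dot{H}^{s}$ norm, where throughout the paper
$$s = \frac{d}{2} - \frac{2}{p}.$$
The problem is called intercritical when $0 < s < 1$. For $d \geq 3$ this means $\frac{4}{d} < p < \frac{4}{d - 2}$. In that range set
\begin{equation}\label{exponents}
q = p + 2, \qquad \vartheta = \frac{dp}{2q} \in (0,1), \qquad a = \frac{p}{1 - \vartheta} > q, \qquad X(I) = L_{t}^{a} L_{x}^{q}(I \times \mathbf{R}^{d}).
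\end{equation}
The $X$ norm is also invariant under $(\ref{scaling})$.

\begin{definition}
A solution on an interval $I$ is a function $u \in C(I; \dot{H}^{s})$ that lies in $X(J)$ for each compact $J \subset I$ and satisfies
$$u(t) = e^{i(t - t_{0}) \Delta} u(t_{0}) - i \int_{t_{0}}^{t} e^{i(t - t') \Delta} F(u(t')) dt', \qquad t, t_{0} \in I.$$
It scatters forward in time if $\sup I = \infty$ and $e^{-it \Delta} u(t)$ converges in $\dot{H}^{s}$ as $t \rightarrow \infty$. Backward scattering is defined in the same way.
\end{definition}

\noindent Every $u_{0} \in \dot{H}^{s}$ has a unique maximal solution, and small data scatter; see $\S 2$. The expected large data result is the following.

\begin{conjecture}\label{conj}
If $0 \leq s \leq 1$, every $u_{0} \in \dot{H}^{s}(\mathbf{R}^{d})$ gives a global solution to $(\ref{nls})$ that scatters.
\end{conjecture}

\noindent At the two endpoints a conservation law controls the critical norm, and the conjecture is known.

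\begin{theorem}
Conjecture $\ref{conj}$ holds when $s = 0$ and when $s = 1$.
\end{theorem}

\noindent \emph{Proof:} For $s = 0$ see \cite{D1}, \cite{D2}, \cite{D3}. For $s = 1$ see \cite{CKSTT}, \cite{RV}, \cite{V}. $\Box$\vspace{5mm}

\noindent When $0 < s < 1$ there is no such law. Scattering holds for data in $H^{1}$ \cite{GV}, and for certain rougher data of finite mass \cite{MMSZ}, \cite{SZ}. A second line of work, begun in \cite{KM}, assumes that the $\dot{H}^{s}$ norm stays bounded and deduces scattering; see \cite{M1}, \cite{M2}, \cite{GMY}. Scattering for radial data in an $L^{1}$-based critical Besov space was obtained in \cite{D4}. To our knowledge, the only intercritical case that has been settled for all radial data in $\dot{H}^{s}$ is the following recent one.

\begin{theorem}
Conjecture $\ref{conj}$ holds for radial data when $d = 3$ and $p = 2$.
\end{theorem}

\noindent \emph{Proof:} See \cite{CSSWZ}. $\Box$\vspace{5mm}

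\noindent That proof relies on exponential decay in frequency, which comes from the fact that the cubic nonlinearity is a polynomial. When $d \geq 4$, no intercritical nonlinearity is a polynomial.\vspace{5mm}

\noindent Conjecture $\ref{conj}$ could fail in two ways. A solution might blow up in finite time. It might also exist forever without scattering, by drawing on the infinite mass of its low frequencies. In this paper we exclude the second possibility for radial data. From now on assume
\begin{equation}\label{range}
d \geq 4, \quad \frac{4}{d} < p < \frac{4}{d - 2}, \qquad \text{or} \qquad d = 3, \quad \frac{4}{3} < p < \frac{12}{7}.
\end{equation}
In particular $p < 2$.

\begin{theorem}\label{main}
There exists $\epsilon_{0}(d,p) > 0$ with the following property. Suppose that $u_{0} \in \dot{H}^{s}$ is radial, $0 < \epsilon \leq \epsilon_{0}$, $T > 0$, and
\begin{equation}\label{T}
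\int \min(|\xi|, T^{-1/2})^{2s} |\hat{u}_{0}(\xi)|^{2} d\xi + \| e^{it \Delta} u_{0} \|_{X([T/3, \infty))}^{2} \leq \epsilon^{2}.
\end{equation}
If the solution to $(\ref{nls})$ exists on $[0, T]$, then it exists on $[0, \infty)$, scatters forward in time, and satisfies $\| u \|_{X([T, \infty))} \lesssim \epsilon$.
\end{theorem}

\noindent For each $u_{0} \in \dot{H}^{s}$, the left side of $(\ref{T})$ tends to zero as $T \rightarrow \infty$. Condition $(\ref{T})$ is therefore not a smallness assumption. It only specifies a time, determined by the free evolution, after which no singularity can form.

\begin{corollary}\label{cor}
Let $u_{0} \in \dot{H}^{s}$ be radial.

1. If the solution exists on $[0, \infty)$, then it is bounded in $\dot{H}^{s}$ there and scatters forward in time.

2. If $E(u_{0}) < \infty$, then the solution is global and scatters in $\dot{H}^{s} \cap \dot{H}^{1}$ in both time directions.
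\end{corollary}

\noindent \textbf{Remark:} This does not prove conjecture $\ref{conj}$. We use radial symmetry, and we do not rule out finite time blowup for data of infinite energy. In the range $(\ref{range})$, the radial conjecture is now equivalent to the absence of such blowup.\vspace{5mm}

\noindent \textbf{Outline of the Proof.} After rescaling $T$ to $1$, the solution is a small, smooth free wave plus a function $w$ of small mass. We know nothing about the derivatives of $w$. The Morawetz estimate of \cite{LS} costs half a derivative, so it does not apply. In \cite{CKSTT} and \cite{D1} Morawetz estimates are localized in frequency, and the resulting errors are controlled using the compactness of a minimal blowup solution. We have no such compactness.

Instead, in $\S 3$ we truncate the Morawetz action at a frequency $1/\ell(|x|)$ that grows rapidly as $x \rightarrow 0$. The truncated action is bounded by the mass. In $\S 4$ we show that its truncation error is smaller than its positive terms when the mass is small.

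In $\S 5$ we localize this estimate. The mass passing near the origin is shared among about $\lambda^{-2}$ time intervals of length $\lambda^{2}$, while rescaling one of them to unit length costs only $\lambda^{-2s}$. Since $s < 1$, some subinterval is better than the original interval. Iterating gives a time $t_{\ast}$ at which the solution is small at every scale. In $\S 6$ we prove that the free evolution of $u(t_{\ast})$ is small in $X$, and the small data theory finishes the proof.

Several ingredients have precedents. Bounded functions of the dilation generator were used as monotone observables in \cite{So}. Weighted estimates at the $L^{2}$ level were used for the radial mass-critical problem in \cite{TVZ}. The ground state substitution in $\S 3$ is as in \cite{FS}. The iteration is modeled on the eventual and partial regularity theory for the Navier--Stokes equations \cite{Le}, \cite{CKN}. Restarting the solution after a quiet period goes back to \cite{LS} and \cite{B}.

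\section{Function spaces and linear estimates}
We write $\langle f, g \rangle = \int f \bar{g}$. Implicit constants may depend on $d$ and $p$. We use the Strichartz estimates and the dispersive estimate
\begin{equation}\label{disp}
\| e^{it \Delta} f \|_{q} \lesssim |t|^{-\vartheta} \| f \|_{q'};
\end{equation}
see \cite{Caz}. Strichartz estimates and Sobolev embedding give
$$\| e^{it \Delta} f \|_{X(\mathbf{R})} \lesssim \| f \|_{\dot{H}^{s}}.$$
By $(\ref{disp})$ and the Hardy--Littlewood--Sobolev inequality in time,
\begin{equation}\label{kato}
\Big\| \int_{t_{0}}^{t} e^{i(t - t') \Delta} (F(u) - F(v)) dt' \Big\|_{X} \lesssim \big\| (\| u \|_{q}^{p} + \| v \|_{q}^{p}) \| u - v \|_{q} \big\|_{L_{t}^{a/(p + 1)}}.
\end{equation}

\begin{theorem}\label{local}
Each $u_{0} \in \dot{H}^{s}$ has a unique maximal solution $u$, on an open interval $I \ni 0$.

1. If $u \in X([0, \sup I))$, then $\sup I = \infty$ and $u$ scatters forward in time. If in addition $u_{0} \in \dot{H}^{1}$, it also scatters in $\dot{H}^{1}$.

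2. If $\| e^{i(t - t_{0}) \Delta} u(t_{0}) \|_{X([t_{0}, \infty))}$ is sufficiently small, then $\| u \|_{X([t_{0}, \infty))}$ is at most twice as large.

3. If $u_{0,n} \rightarrow u_{0}$ in $\dot{H}^{s}$ and $[0, T] \subset I$, then $u_{n} \rightarrow u$ in $X([0, T])$.

4. If $u_{0} \in H^{1}$, then $I = \mathbf{R}$, $u \in C(\mathbf{R}; H^{1})$, and the mass and energy are conserved.
\end{theorem}

\noindent \emph{Proof:} This is the standard theory of \cite{CW}, \cite{Caz}. By $(\ref{kato})$, the Duhamel map is a contraction in the $X$ metric on any interval where the free evolution is small in $X$. This gives existence, uniqueness and part 2. Part 3 follows from $(\ref{kato})$ after dividing $[0, T]$ into intervals on which $u$ is small in $X$. The chain rule \cite{ChW} gives
$$\| |\nabla|^{\sigma} F(u) \|_{L_{t}^{(2/\vartheta)'} L_{x}^{q'}} \lesssim \| u \|_{X}^{p} \| |\nabla|^{\sigma} u \|_{L_{t}^{2/\vartheta} L_{x}^{q}}, \qquad \sigma \in \{ s, 1 \},$$
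and $(2/\vartheta, q)$ is admissible. This propagates the regularity and proves part 1. For part 4 see \cite{Caz}. $\Box$\vspace{5mm}

\noindent We also use the local smoothing estimate \cite{CS}, in dimensions $1$ and $d$. For a fixed $\varphi \in C_{0}^{\infty}$,
\begin{equation}\label{smoothing}
\| \varphi e^{it \Delta} f \|_{L_{t}^{2}([0,1]; H^{1/2})} \lesssim \| f \|_{2}.
\end{equation}

\noindent \textbf{Seminorms on the line.} For an interval $J$ and $0 < \ell \leq \infty$, set
$$[f]_{J, \ell}^{2} = \iint_{x, y \in J, \ |x - y| \leq \ell} \frac{|f(x) - f(y)|^{2}}{|x - y|^{2}} dx dy, \qquad [f]_{J} = [f]_{J, \infty}.$$

\begin{lemma}\label{semi}
If $K \geq 1$, $0 < h \leq \ell$, and $J \cup (J + h)$ is contained in an interval $J'$, then
\begin{equation}\label{chain}
[f]_{J, K \ell} \lesssim_{K} [f]_{J, \ell}, \qquad \| f(\cdot + h) - f \|_{L^{2}(J)}^{2} \lesssim h [f]_{J', \ell}^{2}.
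\end{equation}
Also,
\begin{equation}\label{gn}
\iint_{J \times J} (|f(x)| + |f(y)|)^{p} \frac{|f(x) - f(y)|^{2}}{|x - y|} dx dy \lesssim \| f \|_{L^{2}(J)}^{p} |J|^{1 - p/2} [f]_{J}^{2}.
\end{equation}
\end{lemma}

\noindent \emph{Proof:} For the first bound, divide the segment from $y$ to $x$ into $\lceil K \rceil$ equal parts, apply the triangle inequality, and change variables. For the second, compare $f(x + h)$ and $f(x)$ with $f(y)$ and average over $y \in [x, x + h]$.

To prove $(\ref{gn})$, let $J_{0} \subset J$ have length $h$, and write $f = f_{0} + g$ on $J_{0}$, where $f_{0}$ is the mean of $f$. Then
$$|f_{0}|^{2} \leq h^{-1} \| f \|_{2}^{2}, \qquad \| g \|_{L^{2}(J_{0})}^{2} \lesssim h [f]_{J_{0}}^{2}.$$
Since $p < 2$, H{\"o}lder's inequality and the embedding $H^{1/2} \subset L^{4/(2 - p)}$ give
$$\| g \|_{L^{q}(J_{0})}^{q} \lesssim \| f \|_{2}^{p} h^{1 - p/2} [f]_{J_{0}}^{2}.$$
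Hence
$$\frac{1}{h} \iint_{J_{0} \times J_{0}} (|f(x)| + |f(y)|)^{p} |f(x) - f(y)|^{2} \lesssim \| f \|_{L^{2}(J)}^{p} h^{1 - p/2} [f]_{J_{0}}^{2}.$$
The pairs with $|x - y| \sim h$ are covered by such squares with bounded overlap. Now sum over dyadic $h \leq |J|$. $\Box$\vspace{5mm}

\noindent Fix $\chi_{1} \in C_{0}^{\infty}((\frac{1}{2}, 3))$ with $0 \leq \chi_{1} \leq 1$ and $\chi_{1} = 1$ on $[\frac{3}{4}, \frac{5}{2}]$. Set
$$\chi_{R}(r) = \chi_{1}(r/R), \qquad J_{R} = [R/3, 4R], \qquad \beta = \frac{4 - p}{4q}.$$

\begin{lemma}\label{locstr}
Let $0 < \ell \leq R$, and let $I$ be a compact time interval of length $\tau \leq R \ell$. If $f \in C(I; H^{1}(J_{R}))$ solves $i f_{t} + f_{rr} = G_{1} + G_{2}$, then, with all spacetime norms on $I \times J_{R}$,
\begin{equation}\label{locstr1}
\aligned
\tau^{-\beta} \| \chi_{R} f \|_{L^{q}} \lesssim{}& \min_{t \in I} \| f(t) \|_{L^{2}(J_{R})} + (R \ell)^{-1/2} \| f \|_{L^{2}} + R^{-1/2} \big\| [f]_{J_{R}, \ell} \big\|_{L_{t}^{2}} \\
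&+ \tau^{1/2} \| \chi_{R} G_{1} \|_{L^{2}} + \tau^{\beta} \| \chi_{R} G_{2} \|_{L^{q'}}.
\endaligned
\end{equation}
\end{lemma}

\noindent \emph{Proof:} Rescale to $R = 1$. Multiply $f$ by a cutoff supported inside $J_{1}$ and equal to one on the support of $\chi_{1}$, and call the result $\tilde{f}$. Split $\tilde{f} = f_{lo} + f_{hi}$ at frequency $1/\ell$. By Plancherel's theorem,
$$\| f_{hi} \|_{H^{1/2}} \lesssim [\tilde{f}]_{\mathbf{R}, \ell} \lesssim [f]_{J_{1}, \ell} + \| f \|_{L^{2}(J_{1})}.$$
The function $\chi_{1} f$ solves the Schr{\"o}dinger equation on the line with forcing
$$\chi_{1} (G_{1} + G_{2}) + (2 \chi_{1}' \partial_{r} f_{lo} + \chi_{1}'' f) + 2 \chi_{1}' \partial_{r} f_{hi}.$$
Since $\tau \leq \ell$, the middle term has $L_{t}^{1} L_{r}^{2}$ norm $\lesssim \ell^{-1/2} \| f \|_{L^{2}}$. The last term has compact support, and its $L_{t}^{2} H^{-1/2}$ norm is $\lesssim \| f_{hi} \|_{L_{t}^{2} H^{1/2}}$.

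Apply the Strichartz estimate for the pair $(4q/p, q)$, starting from a time where the minimum is attained. For the last term use the dual of $(\ref{smoothing})$ and the Christ--Kiselev lemma \cite{CK}, which applies because $4q/p > 2$. H{\"o}lder's inequality in time gives the two factors of $\tau^{\beta}$. $\Box$

\section{A Morawetz action bounded by the mass}
In this section and the next we omit the area of the unit sphere from integrals of radial functions. For radial $w$ write
$$z(r) = r^{\frac{d - 1}{2}} w(r), \qquad n = |z|^{2}, \qquad \nu = \frac{(d - 1)p}{2}, \qquad V = |w|^{p} = r^{-\nu} n^{p/2}.$$
Equation $(\ref{nls})$ for $w$ becomes
\begin{equation}\label{zeq}
i z_{t} + z_{rr} = \Big( \frac{c_{d}}{r^{2}} + V \Big) z, \qquad c_{d} = \frac{(d - 1)(d - 3)}{4}.
\end{equation}

\noindent \textbf{The weights.} The action depends on a small parameter $m > 0$, which will be an upper bound for the mass. Let
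$$\gamma = \frac{ps}{1 - p/4} = \frac{2dp - 8}{4 - p}.$$
If $d = 3$, then $(\ref{range})$ says that $0 < \gamma < 1$. In this case fix $k_{0} \in (1 + \gamma, 2)$, and set $r_{1} = 0$ and $\zeta \equiv 1$.

If $d \geq 4$, then $dp^{2} < 16$, which is equivalent to $\gamma < dp/2$. Fix $\gamma_{1}$ with $\max(\gamma, 2) < \gamma_{1} < dp/2$, and set
$$k_{0} = 3 - \frac{s}{4}, \qquad r_{1} = m^{\frac{2}{3s}}, \qquad \zeta(r) = \zeta_{0}(r/r_{1}).$$
Here $\zeta_{0}$ is a fixed smooth nondecreasing function, equal to $r^{\gamma_{1} - k_{0} + 1}$ on $(0, \frac{1}{2}]$ and to $1$ on $[1, \infty)$.

In both cases $1 < k_{0} < d - 1$. For small constants $\eta$ and $\delta$, define
\begin{equation}\label{weights}
\mu(r) = (1 + r^{-\eta})^{-1}, \qquad \ell(r) = \delta r (1 + r^{-\eta})^{-(k_{0} - 1)/\eta} \zeta(r).
\end{equation}
We require $\eta \leq \min(s/4, ps)$, and
\begin{equation}\label{eta}
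\aligned
&(k_{0} - 1)(1 - p/4) \geq ps + \eta &&\text{if } d = 3, \\
&\gamma_{1}(1 - p/4) \geq ps + \eta, \quad \gamma_{1} + \eta < dp/2 &&\text{if } d \geq 4.
\endaligned
\end{equation}
The values of $\eta$ and $\delta$ will be fixed in the proof of proposition $\ref{static}$, depending only on $d$ and $p$. No implicit constant depends on $m$.

We have $\ell \leq \delta r$, and $k(r) = r \ell'/\ell$ satisfies $1 \leq k \lesssim 1$. Moreover,
\begin{equation}\label{slow}
\frac{r \mu'}{\mu} = \frac{\eta}{1 + r^{\eta}}, \qquad k(r) = 1 + \frac{k_{0} - 1}{1 + r^{\eta}} \quad \text{for } r \geq r_{1}.
\end{equation}

\noindent \textbf{The action.} For two radii $x > y > 0$, put $\rho = (x + y)/2$ and $h = x - y$. Let $\psi(\sigma) = (1 - \sigma)_{+}^{3}$, and define a symmetric operator $B$ on radial functions by
\begin{equation}\label{action}
\langle Bw, w \rangle = \iint_{h > 0} b(\rho, h) \, \mathrm{Im} [z(x) \bar{z}(y)] \, d\rho \, dh, \qquad b = \frac{\mu(\rho)}{h} \psi \Big( \frac{h}{\ell(\rho)} \Big).
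\end{equation}
At frequencies much smaller than $1/\ell$, this is approximately the Morawetz action $\frac{1}{4} \int \mu \ell \, \mathrm{Im}(\bar{z} z_{r}) dr$. At much larger frequencies it only records whether a wave is incoming or outgoing.

\begin{lemma}\label{Bbounds}
The value of $Bw$ at radius $r$ depends only on the values of $w$ at radii in $[0.9 r, 1.1 r]$. On radial functions, $B$ is bounded on $L^{2}$, $L^{q}$, $\dot{H}^{1}$ and $H^{1/2}$. The same bounds hold uniformly for all conjugates of $B$ by dilations.
\end{lemma}

\noindent \emph{Proof:} The first assertion follows from $\ell \leq \delta r$. Acting on $z$, the operator $2iB$ has the principal value kernel $\mathrm{sgn}(x - y) b(\rho, |x - y|)$. This equals
$$\mu(y) \frac{1_{|x - y| \leq \ell(y)}}{x - y} + O \Big( \frac{1_{|x - y| \leq 2 \ell(y)}}{\ell(y)} \Big).$$
The operator is therefore dominated by the maximal Hilbert transform and the Hardy--Littlewood maximal function, so it is bounded on $L^{2}(dr)$ and $L^{q}(dr)$. By the first assertion, we may insert any power of $r$ as a weight.

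The commutator of $2iB$ with $\partial_{r}$ has the kernel $\mathrm{sgn}(x - y) b_{\rho}$, where
\begin{equation}\label{brho}
b_{\rho} = \frac{\mu'}{h} \psi(h/\ell) - \frac{\mu \ell'}{\ell^{2}} \psi'(h/\ell).
\end{equation}
The same argument bounds its $L^{2}$ norm, when applied to $z$, by $C \| z/r \|_{2}$. By Hardy's inequality, $\| \nabla w \|_{2} \sim \| z_{r} \|_{2} + \| z/r \|_{2}$, which proves the $\dot{H}^{1}$ bound. These operator norms are unchanged by dilation, and the $H^{1/2}$ bound follows by interpolation. $\Box$\vspace{5mm}

\noindent Let $\omega$ be a constant times a product of powers of $r$, $\ell$ and $\mu$. We write $S(\omega)$ for any function whose $j$-th derivative is $O_{j}(\omega r^{-j})$ for all $j \geq 0$, uniformly in all parameters, including $\eta$ and $\delta$. For example, $\ell = S(\ell)$ and $\mu = S(\mu)$.

\begin{lemma}\label{shift}
Let $0 < \sigma \leq 1$, $x = \rho + \sigma \ell(\rho)/2$ and $y = \rho - \sigma \ell(\rho)/2$. If $G = S(\omega)$, then for all $g \in C_{0}((0, \infty))$ of compact support,
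$$\int G(\rho) (g(x) - g(y)) d\rho = \int g(r) \big[ -\sigma (\ell G)' + S(\sigma^{2} \delta \ell \omega / r) \big] dr,$$
where the function in brackets does not depend on $g$.
\end{lemma}

\noindent \emph{Proof:} Let $|e| \leq \frac{1}{2}$. Since $\ell' \lesssim \delta$, the equation $r = \rho + e \ell(\rho)$ defines a smooth change of variables, and
$$\int G(\rho) g(\rho + e \ell(\rho)) d\rho = \int g \, G_{e} \, dr, \qquad G_{e}(r) = \frac{G(\rho)}{1 + e \ell'(\rho)} = S(\omega).$$
We have $\partial_{e} G_{e} = -\partial_{r}(\ell(\rho) G_{e})$. It follows that $\partial_{e} G_{e}|_{e = 0} = -(\ell G)'$ and $\partial_{e}^{2} G_{e} = S(\ell^{2} \omega / r^{2})$. Apply Taylor's theorem with $e = \pm \sigma/2$. $\Box$\vspace{5mm}

\noindent Write $D = |z(x) - z(y)|^{2}$. The positive terms and the truncation error are
\begin{equation}\label{Gamma}
\Gamma(w) = \iint_{0 < h < \ell(\rho)/2} \mu'(\rho) \frac{D}{h^{2}} d\rho \, dh + \int \frac{\mu \ell}{r} \Big( \frac{1}{r^{2}} + V \Big) n \, dr + \int_{0}^{r_{1}} n \, dr,
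\end{equation}
\begin{equation}\label{error}
\mathcal{E}(w) = \iint_{0 < h < \ell(\rho)} \mu(\rho) \rho^{-\nu} (|z(x)| + |z(y)|)^{p} \frac{D}{h} d\rho \, dh.
\end{equation}

\begin{proposition}\label{static}
There exist $c, C > 0$ such that for every radial $w \in H^{1}$,
\begin{equation}\label{static1}
Q(w) := 2 \, \mathrm{Re} \langle i \Delta w - i F(w), Bw \rangle \geq c \, \Gamma(w) - C \mathcal{E}(w) - C m^{7/6}.
\end{equation}
\end{proposition}

\noindent \emph{Proof:} Both sides are continuous on $H^{1}$. For $Q$ this follows from lemma $\ref{Bbounds}$. For $\mathcal{E}$, use $|z(r)|^{2} \lesssim \min(r, 1) \| w \|_{H^{1}}^{2}$ and the bound $\rho^{p/2 - \nu} \ell^{2} \lesssim 1$ for $\rho \leq 1$. So we may assume that $z \in C_{0}^{\infty}((0, \infty))$.

For a real function $f$ write $\overline{f} = (f(x) + f(y))/2$. Then $\mathrm{Re}[z(x) \bar{z}(y)] = \overline{n} - D/2$. Differentiate $(\ref{action})$ in the direction given by $(\ref{zeq})$. Since $\partial_{x}^{2} - \partial_{y}^{2} = 2 \partial_{\rho} \partial_{h}$,
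$$Q = \iint b \, \big[ 2 \partial_{\rho} \partial_{h} + c_{d}(y^{-2} - x^{-2}) + V(y) - V(x) \big] (\overline{n} - D/2) \, d\rho \, dh.$$
Integrate by parts in the term containing $\partial_{\rho} \partial_{h} D$. There are no boundary terms, because $b_{\rho} D$ vanishes at $h = 0$ and at $h = \ell$. By $(\ref{brho})$,
$$-b_{\rho h} = \mu' \Big( \frac{\psi}{h^{2}} - \frac{\psi'}{h \ell} \Big) + \frac{\mu \ell'}{\ell^{3}} \psi''.$$
Both terms are nonnegative. Let $K_{1}$ and $K_{2}$ be their integrals against $D$. Then
\begin{equation}\label{Qsum}
\aligned
Q = K_{1} + K_{2} &+ \frac{1}{2} \iint b \, (n''(x) - n''(y)) + c_{d} \iint b \, (y^{-2} - x^{-2})(\overline{n} - D/2) \\
&+ \iint b \, (V(y) - V(x))(\overline{n} - D/2).
\endaligned
\end{equation}
The first term of $\Gamma$ is at most $8 K_{1}$.\vspace{3mm}

\noindent \emph{The linear terms.} Substitute $h = \sigma \ell(\rho)$, and note that $\int_{0}^{1} \psi = \frac{1}{4}$ and $\int_{0}^{1} \sigma^{2} \psi'' = \frac{1}{2}$. By lemma $\ref{shift}$ with $G = \mu$,
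\begin{equation}\label{A}
\iint b \, (g(x) - g(y)) = \int g \Big[ -\frac{1}{4} (\mu \ell)' + S(\delta \mu \ell / r) \Big] dr.
\end{equation}
Take $g = n''$ and integrate by parts twice. The third term in $(\ref{Qsum})$ becomes
$$\int n \Big[ -\frac{1}{8} (\mu \ell)''' + O(\delta \mu \ell / r^{3}) \Big] dr.$$

Next, $b \, (y^{-2} - x^{-2}) = 2 \mu \psi \rho^{-3}(1 + O(\delta))$. Since $\psi \lesssim \psi''$ and $\ell'/\ell^{3} \geq \delta^{-2} \rho^{-3}$, the fourth term in $(\ref{Qsum})$ is at least
$$\Big( \frac{c_{d}}{2} - C \delta \Big) \int \frac{\mu \ell}{r^{3}} n \, dr - C \delta^{2} K_{2}.$$

To bound $K_{2}$ from below, let $\Phi = r \ell^{-1/2}$. We have the identity
$$D = (\Phi(x) - \Phi(y)) \Big( \frac{n(x)}{\Phi(x)} - \frac{n(y)}{\Phi(y)} \Big) + \Phi(x) \Phi(y) \Big| \frac{z(x)}{\Phi(x)} - \frac{z(y)}{\Phi(y)} \Big|^{2}.$$
Discard the last term, and apply lemma $\ref{shift}$ with $g = n/\Phi$ and
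$$G = \frac{\mu \ell'}{\ell^{2}} (\Phi(x) - \Phi(y)) = \sigma \frac{\mu \ell' \Phi'}{\ell} + S(\sigma \delta \mu \Phi / r^{2}).$$
This gives
$$K_{2} \geq \int n \Big[ -\frac{(\mu \ell' \Phi')'}{2 \Phi} - C \delta \frac{\mu \ell}{r^{3}} \Big] dr.$$
Altogether, the second, third and fourth terms in $(\ref{Qsum})$ add up to at least $\frac{1}{4} \int U n \, dr$, where
$$U = -\frac{2 (\mu \ell' \Phi')'}{\Phi} - \frac{1}{2} (\mu \ell)''' + (2 c_{d} - C \delta) \frac{\mu \ell}{r^{3}}.$$
For all $r$ we have $|U| \lesssim \mu \ell / r^{3}$. For $r \geq r_{1}$, use $(\ref{slow})$ and $r \Phi'/\Phi = 1 - k/2$ to obtain
$$\aligned
\frac{r^{3} U}{\mu \ell} &= \frac{k(k - 2)^{2}}{2} - \frac{k(k - 1)(k - 2)}{2} + 2 c_{d} + O(\eta + \delta) \\
&= \frac{(d - 1 - k)(d - 3 + k)}{2} + O(\eta + \delta).
\endaligned$$
In this region $1 \leq k \leq k_{0} < d - 1$. We now fix $\eta$ and $\delta$ so small that
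\begin{equation}\label{U}
U \gtrsim \mu \ell / r^{3} \qquad \text{for } r \geq r_{1}.
\end{equation}
From here on, constants may depend on $\eta$ and $\delta$.\vspace{3mm}

\noindent \emph{The nonlinear term.} Let $\Pi = n^{q/2}$. Then
$$(n(y)^{p/2} - n(x)^{p/2}) \, \overline{n} = \frac{p}{q} (\Pi(y) - \Pi(x)) + O(\overline{n}^{\, p/2} D),$$
$$\overline{n^{p/2}} \, \overline{n} = \overline{\Pi} + O(\overline{n}^{\, p/2} D).$$
Indeed, each remainder is a continuous function of $(|z(x)|, |z(y)|)$, homogeneous of degree $q$, that is smooth near the diagonal and vanishes there to second order.

Apply the identity
$$(fg)(y) - (fg)(x) = \overline{f} \, (g(y) - g(x)) + (f(y) - f(x)) \, \overline{g}$$
with $f = r^{-\nu}$, first to $g = n^{p/2}$ and then to $g = \Pi$. Since $f$ is decreasing and $p/q < 1$,
$$(V(y) - V(x))(\overline{n} - D/2) \geq \frac{p}{q} \big( (Vn)(y) - (Vn)(x) \big) - C \rho^{-\nu} \overline{n}^{\, p/2} D.$$
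By $(\ref{A})$ and $(\mu \ell)' \geq \mu \ell / r$, the last term in $(\ref{Qsum})$ is at least
\begin{equation}\label{potential}
c \int \frac{\mu \ell}{r} V n \, dr - C \mathcal{E}(w).
\end{equation}
When $d = 3$, $(\ref{U})$ and $(\ref{potential})$ complete the proof.\vspace{3mm}

\noindent \emph{The region $r \leq r_{1}$.} Let $d \geq 4$. In this region
$$\omega := \mu \ell / r \sim r^{\eta} r_{1}^{k_{0} - 1} (r/r_{1})^{\gamma_{1}}.$$
For any $\kappa > 0$, Young's inequality gives
$$(\omega r^{-2} + 1) |w|^{2} \leq \kappa \omega |w|^{q} + C_{\kappa} (\omega r^{-2 - 4/p} + \omega^{-2/p}).$$
By $(\ref{eta})$, $\eta \leq s/4$, and $d - 4/p = 2s$,
$$\int_{0}^{r_{1}} (\omega r^{-2 - 4/p} + \omega^{-2/p}) r^{d - 1} dr \lesssim r_{1}^{k_{0} - 3 + 2s} + r_{1}^{d - 2(k_{0} - 1 + \eta)/p} \lesssim r_{1}^{7s/4} = m^{7/6}.$$
Thus, up to $O(m^{7/6})$, half of the positive term in $(\ref{potential})$ controls any fixed multiple of $\int_{0}^{r_{1}} (\mu \ell / r^{3} + 1) n \, dr$. This absorbs the negative part of $U$ and supplies the remaining terms of $\Gamma$. $\Box$

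\section{Error terms}
Fix a radial $\varphi_{0} \in C_{0}^{\infty}(\{ 1 < |x| < 8 \})$ that equals one for $2 \leq |x| \leq 5$. Define
\begin{equation}\label{G}
\mathcal{G}(w) = \int_{|x| \leq 8} |w|^{2} dx + \| \varphi_{0} w \|_{H^{1/2}}^{2} + \int_{|x| \geq 1} |w|^{q} dx.
\end{equation}
We claim that
\begin{equation}\label{GGamma}
\mathcal{G}(w) \lesssim \Gamma(w).
\end{equation}
For the first term, $\mu \ell / r^{3} \gtrsim 1$ on $(r_{1}, 8]$ because $k_{0} + \eta \leq 3$. The second is bounded by $C \| z \|_{H^{1/2}([1,8])}^{2}$, which is $\lesssim \Gamma(w)$ by $(\ref{chain})$. For the third, $\mu \ell / r \gtrsim 1$ when $r \geq 1$.

\begin{theorem}\label{morawetz}
There exist $m_{0}, c_{1} > 0$ with the following property. Let $0 < m \leq m_{0}$ and $0 < t_{0} \leq m^{-1/6}$. Let $w \in C([0, t_{0}]; H^{1})$ be a radial solution to
$$i w_{t} + \Delta w = F(w) + g,$$
where $g \in C([0, t_{0}]; H^{-1})$ vanishes for $|x| < 10$. Suppose that for all $t \in [0, t_{0}]$,
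\begin{equation}\label{hyp}
\| w(t) \|_{2}^{2} \leq m, \qquad \int_{0}^{t} |\langle g, Bw \rangle| dt' \leq m + c_{1} \int_{0}^{t} \mathcal{G}(w) dt'.
\end{equation}
Then
$$\int_{0}^{t_{0}} \mathcal{G}(w) dt \lesssim m.$$
\end{theorem}

\noindent \textbf{Remark:} The $H^{1}$ regularity only justifies the computations. The constants do not depend on the $H^{1}$ norm.\vspace{5mm}

\noindent \emph{Proof:} Let $Z(t) = \int_{0}^{t} \Gamma(w) dt'$. By lemma $\ref{Bbounds}$, $|\langle Bw, w \rangle| \lesssim m$ and
$$\frac{d}{dt} \langle Bw, w \rangle = Q(w) + 2 \, \mathrm{Im} \langle g, Bw \rangle.$$
Choose $c_{1}$ small. Then proposition $\ref{static}$, $(\ref{GGamma})$ and $(\ref{hyp})$ imply
\begin{equation}\label{Z}
Z(t) \lesssim m + \int_{0}^{t} \mathcal{E}(w) dt'.
\end{equation}
We will show that for each fixed $A \geq 1$,
\begin{equation}\label{claim}
Z(t) \leq Am \quad \Longrightarrow \quad \int_{0}^{t} \mathcal{E}(w) dt' \leq o(1) (Z(t) + m),
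\end{equation}
where $o(1)$ depends only on $A$ and $m$, and tends to zero with $m$. Taking $A$ large and then $m_{0}$ small, the theorem follows from $(\ref{Z})$ by a continuity argument. So assume that $Z = Z(t) \leq Am$.\vspace{3mm}

\noindent \emph{Step 1: The region $\rho \geq \frac{1}{2}$.} Cover this part of the domain of $(\ref{error})$ by squares $J \times J$ with bounded overlap and $|J| \sim \ell$. Apply $(\ref{gn})$ on each square, and then $(\ref{chain})$. The contribution to $\mathcal{E}$ is bounded by a constant times
$$\sup_{\rho \geq 1/2} \frac{\mu}{\mu'} \rho^{-\nu} \ell^{1 - p/2} m^{p/2} \, \Gamma \lesssim \sup_{\rho \geq 1/2} \rho^{\eta - ps} m^{p/2} \, \Gamma \lesssim m^{p/2} \, \Gamma.$$
Here we used $2 - \nu - p/2 = -ps$ and $\eta \leq ps$.\vspace{3mm}

\noindent \emph{Step 2: A Strichartz bound near the origin.} For dyadic $R \leq 1$, set
$$\ell_{R} = \ell(2R), \qquad \tau_{R} = R \ell_{R}, \qquad J_{R}' = [R/4, 5R],$$
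and
$$\Gamma_{R} = \frac{1}{R} [z]_{J_{R}', \ell_{R}}^{2} + \frac{\ell_{R}}{R^{3}} \int_{J_{R}'} n \, dr + \frac{\ell_{R}}{R} \int_{J_{R}'} V n \, dr.$$
On $J_{R}'$, the function $z$ solves $(\ref{zeq})$. By $(\ref{slow})$ and $(\ref{chain})$,
\begin{equation}\label{sumGamma}
\sum_{R \leq 1} \mu(R) \Gamma_{R} \lesssim \Gamma.
\end{equation}
The weight $\ell$ was chosen so that
\begin{equation}\label{Theta}
\Theta := \sup_{R \leq 1} m^{p/2} R^{-\nu} \tau_{R}^{1 - p/4} \mu(R)^{-p/2} \rightarrow 0 \quad \text{as } m \rightarrow 0.
\end{equation}
Indeed, the quantity in the supremum is
$$\lesssim m^{p/2} R^{-ps - \eta} (\ell_{R}/R)^{1 - p/4}.$$
When $d = 3$, this is $O(m^{p/2})$ by $(\ref{eta})$. When $d \geq 4$, it is comparable to a power of $R$ on $[r_{1}, 1]$, and by $(\ref{eta})$ it is comparable to a nondecreasing power on $(0, r_{1}]$. It therefore suffices to check the two values $R = 1$ and $R = r_{1}$. The first gives $O(m^{p/2})$. The second gives $r_{1}$ raised to the power
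$$-\frac{ps}{4} - \eta + (k_{0} - 1) \Big( 1 - \frac{p}{4} \Big) > -\frac{1}{2} - \frac{1}{4} + \frac{7}{8} > 0.$$
This proves $(\ref{Theta})$.

For $t' \leq t$, let
$$\Lambda(t') = \sup_{R \leq 1} \ \sup_{I \subset [0, t'], \ |I| \leq \tau_{R}} \tau_{R}^{-\beta} \mu(R)^{1/2} \| z \|_{L^{q}(I \times [R, 2R])}.$$
Since $z$ is bounded and $\beta < 1/q$, this is a continuous function of $t'$ that vanishes at zero. Apply lemma $\ref{locstr}$ with $f = z$, $G_{1} = c_{d} r^{-2} z$ and $G_{2} = Vz$. By $(\ref{sumGamma})$,
$$\tau_{R}^{-\beta} \| z \|_{L^{q}(I \times [R, 2R])} \lesssim m^{1/2} + \Big( \frac{Z}{\mu(R)} \Big)^{1/2} + \tau_{R}^{\beta} R^{-\nu} \| z \|_{L^{q}(I \times J_{R})}^{p + 1}.$$
If $R \geq \frac{1}{2}$, the potential term of $\Gamma$ bounds the last term by $C Z^{(p + 1)/q} \lesssim (Am)^{1/2}$. If $R \leq \frac{1}{4}$, then $I \times J_{R}'$ is covered by a bounded number of the rectangles that appear in $\Lambda$. Since $q \beta = 1 - p/4$, we obtain
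$$\Lambda \lesssim (Am)^{1/2} + \Theta m^{-p/2} \Lambda^{p + 1}.$$
By $(\ref{Theta})$ and continuity, $\Lambda(t) \lesssim (Am)^{1/2}$ when $m$ is small.

Consequently, if $R \leq \frac{1}{4}$, $0 < h \leq \ell_{R}$, and $I \subset [0, t]$ has length $\tau \leq Rh$, then
\begin{equation}\label{theta}
\theta := \tau^{2 \beta} R^{-\nu} \| z \|_{L^{q}(I \times J_{R}')}^{p} \lesssim (h/\ell_{R})^{2 \beta} A^{p/2} \Theta.
\end{equation}

\noindent \emph{Step 3: The region $\rho \leq \frac{1}{2}$.} Take $R$, $h$ and $I$ as in $(\ref{theta})$. Let $z^{h} = z(\cdot + h)$ and $f = z^{h} - z$. On $J_{R}$, $f$ solves the equation of lemma $\ref{locstr}$ with
$$|G_{1}| \lesssim R^{-2} |f| + h R^{-3} |z|,$$
$$|G_{2}| \lesssim R^{-\nu} (|z| + |z^{h}|)^{p} |f| + \frac{h}{R} R^{-\nu} |z|^{p + 1}.$$
By $(\ref{chain})$ and the triangle inequality,
\begin{equation}\label{fbound}
\| f \|_{L^{2}(J_{R})}^{2} \lesssim R h \, \Gamma_{R}, \qquad [f]_{J_{R}, \ell_{R}}^{2} \lesssim R \, \Gamma_{R}.
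\end{equation}
Hence the second, third and fourth terms on the right side of $(\ref{locstr1})$ are $\lesssim (\int_{I} \Gamma_{R})^{1/2}$. By H{\"o}lder's inequality, the last term is
$$\lesssim \theta \tau^{-\beta} \| \chi_{R} f \|_{L^{q}} + \frac{h}{R} \theta^{1/2} \big( R^{-\nu} \| z \|_{L^{q}(I \times J_{R}')}^{q} \big)^{1/2}.$$
The first summand is absorbed into the left side. The second is $\lesssim (\int_{I} \Gamma_{R})^{1/2}$, since $(h/R)^{2} \leq \ell_{R}/R$. Using H{\"o}lder's inequality again,
\begin{equation}\label{window}
R^{-\nu} \int_{I} \int (|z| + |z^{h}|)^{p} |\chi_{R} f|^{2} dr \, dt' \lesssim \theta \Big( \min_{I} \| f \|_{L^{2}(J_{R})}^{2} + \int_{I} \Gamma_{R} \, dt' \Big).
\end{equation}

Divide $[0, t]$ into intervals of length $Rh$ and at most one shorter interval. On a full interval, the minimum in $(\ref{window})$ is $\lesssim \int_{I} \Gamma_{R}$ by $(\ref{fbound})$. On the short interval it is $\lesssim m$. Sum over these intervals, multiply by $\mu(R)/h$, and integrate over $0 < h \leq \ell_{R}$ using $(\ref{theta})$. This shows that the region $R \leq \rho \leq 2R$ contributes
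$$\lesssim A^{p/2} \Theta \, \mu(R) \Big( m + \int_{0}^{t} \Gamma_{R} \, dt' \Big)$$
to $\int_{0}^{t} \mathcal{E}$. Finally, sum over $R \leq \frac{1}{4}$, using $(\ref{sumGamma})$ and $\mu(R) \leq R^{\eta}$. Together with step 1, this proves $(\ref{claim})$. $\Box$

\section{Passing to small scales}
In this section and in lemma $\ref{duhamel}$, $u \in C(\mathbf{R}; H^{1})$ is a radial solution to $(\ref{nls})$. Set
$$\mathcal{N}(u) = \int_{0}^{1} \mathcal{G}(u(t)) dt.$$

\begin{lemma}\label{start}
If $\epsilon$ is sufficiently small and $\int \min(|\xi|, 1)^{2s} |\hat{u}_{0}|^{2} d\xi \leq \epsilon^{2}$, then $\mathcal{N}(u) \lesssim \epsilon^{2}$.
\end{lemma}

\noindent \emph{Proof:} Let $v = e^{it \Delta} P_{\leq 1} u_{0}$, where $P_{\leq 1}$ is a smooth radial Littlewood--Paley projection. The Sobolev and Bernstein inequalities give
$$\| v(t) \|_{r} + \| \nabla v(t) \|_{r} \lesssim \epsilon \qquad \text{for } dp/2 \leq r \leq \infty.$$
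This includes $r = q$ and $r = 2(p + 1)$.

Let $\chi$ be a smooth radial function with $0 \leq \chi \leq 1$ that vanishes for $|x| \leq 10$ and equals one for $|x| \geq 11$. Then $w = u - \chi v$ satisfies $\| w(0) \|_{2} \lesssim \epsilon$ and
$$i w_{t} + \Delta w = F(w) + g, \qquad g = F(w + \chi v) - F(w) - [\Delta, \chi] v.$$
If $p \leq 1$, then $|v| |w|^{p} \leq |v|^{p + 1} + |v|^{p} |w|$. If $p > 1$, then $|w|^{p} \leq |w| + |w|^{p + 1}$. So, with $\kappa = \min(p, 1)$,
$$|g| \lesssim 1_{|x| \geq 10} \big( |[\Delta, \chi] v| + |v|^{p + 1} + \epsilon^{\kappa} |w| + \epsilon^{\kappa} |w|^{p + 1} \big).$$
By lemma $\ref{Bbounds}$,
\begin{equation}\label{force1}
|\langle g, w \rangle| + |\langle g, Bw \rangle| \lesssim \epsilon \| w \|_{2} + \epsilon^{\kappa} (\| w \|_{2}^{2} + \mathcal{G}(w)).
\end{equation}

Let $m = C_{1} \epsilon^{2}$ with $C_{1}$ large. Suppose that $\| w \|_{2}^{2} \leq m$ on $[0, t_{0}]$, where $t_{0} \leq 1$. For small $\epsilon$, $(\ref{force1})$ implies $(\ref{hyp})$, and so $\int_{0}^{t_{0}} \mathcal{G}(w) \lesssim m$. Since $\frac{d}{dt} \| w \|_{2}^{2} = 2 \, \mathrm{Im} \langle g, w \rangle$, we have on this interval
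$$\| w(t) \|_{2}^{2} \leq C(\epsilon^{2} + \epsilon m^{1/2} + \epsilon^{\kappa} m) \leq m/2.$$
By continuity we may take $t_{0} = 1$. Finally, $\mathcal{G}(u) \lesssim \mathcal{G}(w) + \| v \|_{q}^{q}$. $\Box$\vspace{5mm}

\noindent Fix a smooth radial $\varphi$ with $0 \leq \varphi \leq 1$ that equals one for $|x| \leq 3$ and vanishes for $|x| \geq 4$.

\begin{lemma}\label{step}
There exist $\lambda \in (0, \frac{1}{10})$ and $\epsilon_{1} > 0$ with the following property. If $\mathcal{N}(u) \leq \epsilon^{2}$ and $0 < \epsilon \leq \epsilon_{1}$, then
\begin{equation}\label{locmass}
\sup_{0 \leq t \leq 1} \| \varphi u(t) \|_{2} \lesssim \epsilon.
\end{equation}
Moreover, there is an interval $[t_{1}, t_{1} + \lambda^{2}] \subset [\frac{1}{3}, \frac{2}{3}]$ such that the solution
$$u^{(1)}(t,x) = \lambda^{2/p} u(t_{1} + \lambda^{2} t, \lambda x)$$
satisfies $\mathcal{N}(u^{(1)}) \leq \epsilon^{2}/4$.
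\end{lemma}

\noindent \emph{Proof:} The constants in this proof do not depend on $\lambda$. The function $w = \varphi u$ solves
$$i w_{t} + \Delta w = F(w) + g, \qquad g = (\varphi - \varphi^{p + 1}) F(u) + [\Delta, \varphi] u.$$
The forcing $g$ is supported in $3 \leq |x| \leq 4$. Let $B'$ be the identity or any conjugate of $B$ by a dilation. Near the support of $g$ we have $B' w = B'(\varphi \varphi_{0} u)$. Lemma $\ref{Bbounds}$ therefore gives
\begin{equation}\label{force2}
|\langle g, B' w \rangle| \lesssim \int_{|x| \geq 1} |u|^{q} dx + \| \varphi_{0} u \|_{H^{1/2}}^{2} \leq \mathcal{G}(u).
\end{equation}
At some time in $[0,1]$ we have $\| w \|_{2} \leq \epsilon$. The mass identity and $(\ref{force2})$ then prove $(\ref{locmass})$.

Now let $\tilde{u}$ and $\tilde{w}$ be the rescalings $(\ref{scaling})$ of $u$ and $w$, and let $\tilde{g}$ be the forcing in the equation for $\tilde{w}$. It vanishes for $|x| < 3/\lambda$. By $(\ref{locmass})$ and $(\ref{force2})$,
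$$\sup_{[0, \lambda^{-2}]} \| \tilde{w} \|_{2}^{2} + \int_{0}^{\lambda^{-2}} |\langle \tilde{g}, B \tilde{w} \rangle| dt \leq m := C \lambda^{-2s} \epsilon^{2}.$$
If $\epsilon_{1}$ is small depending on $\lambda$, then $m \leq m_{0}$ and $\lambda^{-2} \leq m^{-1/6}$, so theorem $\ref{morawetz}$ applies. Since $\tilde{u} = \tilde{w}$ for $|x| \leq 3/\lambda$,
$$\int_{0}^{\lambda^{-2}} \mathcal{G}(\tilde{u}) dt \leq \int_{0}^{\lambda^{-2}} \mathcal{G}(\tilde{w}) dt + \lambda^{-2s} \int_{0}^{1} \int_{|x| \geq 3} |u|^{q} dx dt \lesssim \lambda^{-2s} \epsilon^{2}.$$
The middle third of $[0, \lambda^{-2}]$ contains at least $\lambda^{-2}/4$ nonoverlapping intervals of length one. On one of them, the integral of $\mathcal{G}(\tilde{u})$ is at most $C \lambda^{2 - 2s} \epsilon^{2}$. Since $s < 1$, we can fix $\lambda$ so that $C \lambda^{2 - 2s} \leq \frac{1}{4}$. $\Box$

\section{Duhamel terms}
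From now on $\lambda$ is fixed as in lemma $\ref{step}$. We have no uniform bound for $F(u)$ near the origin. We will instead use the equation to move that part of the Duhamel integral to an annulus.

\begin{lemma}\label{duhamel}
If $\mathcal{N}(u) \leq \epsilon^{2} \leq \epsilon_{1}^{2}$ and $0 \leq t_{1} \leq 1$, then
$$\Big\| \int_{0}^{t_{1}} e^{i(t - t') \Delta} F(u(t')) dt' \Big\|_{X([t_{1} + \lambda^{2}/3, \infty))} \lesssim \epsilon.$$
\end{lemma}

\noindent \emph{Proof:} For the times involved, $t - t' \gtrsim 1 + t$. Since $a \vartheta > q \vartheta > 2$, it is enough to bound the $L_{x}^{q}$ norm by $C \epsilon (1 + t)^{-\vartheta}$.

For the part $(1 - \varphi) F(u)$, this follows from $(\ref{disp})$, because
$$\| (1 - \varphi) F(u) \|_{L_{t}^{1} L_{x}^{q'}([0,1] \times \mathbf{R}^{d})} \lesssim \epsilon^{2/q'} \leq \epsilon.$$
For the other part, write $\varphi F(u) = (i \partial_{t} + \Delta)(\varphi u) - [\Delta, \varphi] u$. Its Duhamel integral is
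$$i e^{i(t - t_{1}) \Delta} \varphi u(t_{1}) - i e^{it \Delta} \varphi u(0) - H(t), \qquad H(t) = \int_{0}^{t_{1}} e^{i(t - t') \Delta} [\Delta, \varphi] u(t') dt'.$$
By $(\ref{locmass})$, $\| \varphi u \|_{q'} \lesssim \epsilon$, so $(\ref{disp})$ handles the first two terms. The dual of $(\ref{smoothing})$ gives
$$\| H(t) \|_{2} \lesssim \| \varphi_{0} u \|_{L_{t}^{2}([0,1]; H^{1/2})} \leq \epsilon.$$

On radial functions, $e^{i \tau \Delta}$ has the kernel
$$K_{\tau}(x, r) = c \, \tau^{-d/2} e^{i(|x|^{2} + r^{2})/4 \tau} j \Big( \frac{|x| r}{2 \tau} \Big)$$
with respect to $r^{d - 1} dr$, where $j$ is the Fourier transform of the surface measure of the unit sphere. Both $j(\varrho)$ and $j'(\varrho)$ are $O((1 + \varrho)^{-(d - 1)/2})$. Because $d \geq 3$, it follows that
$$|K_{\tau}| + |\partial_{r} K_{\tau}| \lesssim \tau^{-d/2} \qquad \text{for } 3 \leq r \leq 4, \quad \tau \gtrsim 1.$$
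Integrating by parts in $r$ to remove the derivative from $u$, we obtain
$$\| H(t) \|_{\infty} \lesssim (1 + t)^{-d/2} \int_{0}^{1} \int_{|x| \leq 4} |u| \, dx dt' \lesssim \epsilon (1 + t)^{-d/2}.$$
Interpolation gives $\| H(t) \|_{q} \lesssim \epsilon (1 + t)^{-\vartheta}$. $\Box$\vspace{5mm}

\noindent \emph{Proof of theorem $\ref{main}$:} Rescale so that $T = 1$. Suppose first that $u_{0} \in H^{1}$. By lemma $\ref{start}$, $\mathcal{N}(u) \lesssim \epsilon^{2}$.

Apply lemma $\ref{step}$ repeatedly. This produces intervals $I_{j} = [a_{j}, a_{j} + \lambda^{2j}]$, with $I_{0} = [0,1]$ and $I_{j + 1}$ contained in the middle third of $I_{j}$, such that
$$u^{(j)}(t,x) = \lambda^{2j/p} u(a_{j} + \lambda^{2j} t, \lambda^{j} x) \quad \text{satisfies} \quad \mathcal{N}(u^{(j)}) \lesssim 4^{-j} \epsilon^{2}.$$
The intervals shrink to a time $t_{\ast} \in [\frac{1}{3}, \frac{2}{3}]$, and $t_{\ast} \geq a_{j + 1} + \lambda^{2j + 2}/3$ for every $j$. Apply lemma $\ref{duhamel}$ to $u^{(j)}$. Since the $X$ norm is scale invariant,
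$$\Big\| \int_{a_{j}}^{a_{j + 1}} e^{i(t - t') \Delta} F(u(t')) dt' \Big\|_{X([t_{\ast}, \infty))} \lesssim 2^{-j} \epsilon.$$
The intervals $[a_{j}, a_{j + 1})$ partition $[0, t_{\ast})$. For $t > t_{\ast}$, the Duhamel integral over $[0, t_{\ast}]$ converges absolutely in $L^{q}$, so we may sum these bounds:
$$\| e^{i(t - t_{\ast}) \Delta} u(t_{\ast}) \|_{X([t_{\ast}, \infty))} \leq \| e^{it \Delta} u_{0} \|_{X([1/3, \infty))} + C \sum_{j \geq 0} 2^{-j} \epsilon \lesssim \epsilon.$$
By part 2 of theorem $\ref{local}$, if $\epsilon_{0}$ is small then
\begin{equation}\label{final}
\| u \|_{X([1, \infty))} \lesssim \epsilon.
\end{equation}
The constant does not depend on $\| u_{0} \|_{H^{1}}$.

Now let $u_{0} \in \dot{H}^{s}$ be a general radial datum whose solution exists on $[0,1]$. Choose radial $u_{0,n} \in H^{1}$ converging to $u_{0}$ in $\dot{H}^{s}$. For large $n$ they satisfy $(\ref{T})$ with $2 \epsilon$ in place of $\epsilon$, so their solutions satisfy $(\ref{final})$. By part 3 of theorem $\ref{local}$, $\| u \|_{X([1, t])} \lesssim \epsilon$ for every $t > 1$ in the lifespan of $u$. Since $u \in X([0,1])$, part 1 shows that $u$ exists on $[0, \infty)$ and scatters. $\Box$\vspace{5mm}

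\noindent \emph{Proof of corollary $\ref{cor}$:} By dominated convergence, $(\ref{T})$ holds for large $T$. This proves part 1.

If $E(u_{0}) < \infty$, then $u_{0} \in \dot{H}^{s} \cap \dot{H}^{1}$. This space embeds in $L^{q}$, since $dp/2 < q < 2d/(d - 2)$. Approximate $u_{0}$ in it by $H^{1}$ data. Conservation of energy and part 3 of theorem $\ref{local}$ give
$$\| u \|_{X([0, t])} \lesssim t^{1/a} E(u_{0})^{1/q}$$
throughout the forward lifespan. By part 1 of that theorem, $u$ exists on $[0, \infty)$. Theorem $\ref{main}$ now gives $u \in X([0, \infty))$, and hence scattering in $\dot{H}^{s} \cap \dot{H}^{1}$. Negative times follow by time reversal. $\Box$

\end{document}
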